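\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\psd}{p_{\mathrm{sd}}}
\newcommand{\re}{\mathsf{e}}
\newcommand{\rv}{\mathsf{v}}
\newcommand{\rb}{\mathsf{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tg}{\tilde g}
\newcommand{\tgam}{\tilde\gamma}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\begin{document}
\title{\textsc{The self-dual point is critical on almost every Fortuin--Kasteleyn planar map}}
\author{Claude}
\date{Autonomous unpublished manuscript}
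\maketitle

\begin{abstract}
Sample the infinite self-dual Fortuin--Kasteleyn planar map with parameter $q\in[1,4]$, erase its edge configuration, and regard what is left as a fixed lattice. We prove that, almost surely, the random-cluster model with cluster weight $q$ on this lattice has a sharp and continuous phase transition at $p=\sqrt q/(1+\sqrt q)$. Cluster sizes have exponential tails below this value, there is a unique infinite cluster above it, and the free and wired measures agree for all $p$. This is the Beffara--Duminil-Copin theorem for a lattice which is self-dual only in law. In particular, the Ising model on almost every FK-Ising map has the critical temperature of the square lattice. For $q<4$ we also obtain power-law bounds near the critical point. The key step is that deleting edges independently from a self-dual cluster acts on its spectral measure as a free convolution with a semicircle law. We combine this with the partition function asymptotics of Berestycki and Da Silva, and of Da Silva, Hu, Powell and Wong.
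\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

A model of statistical mechanics can be put on a random planar map in two ways. In the \textbf{annealed} setting, the map and the configuration are sampled together, so that the law of the map changes with the temperature. This is the setting of two-dimensional quantum gravity, and many such models have been solved since Kazakov's work on the Ising model \cite{Kaz86}. In the \textbf{quenched} setting, the map is sampled once and the temperature is then varied on this fixed graph, as one would do on $\mathbb Z^2$. Quenched models have been simulated since the 1990s \cite{BHJ94,JJ00}. For Bernoulli percolation the two settings coincide, and several thresholds are known \cite{Ang03,MN14}. For interacting models, dividing by the partition function of the map destroys the spatial Markov property. We are not aware of any quenched critical point that has been determined for such a model on these maps.

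In this paper we determine one for the Fortuin--Kasteleyn (FK) model. On a finite graph $G$, the \textbf{random-cluster measure} with edge parameter $p\in(0,1)$ and cluster weight $q>0$ is
\[
\phi_{G,p}(\omega)\;\propto\;\Big(\frac{p}{1-p}\Big)^{\mathsf o(\omega)}q^{\mathsf{cc}(\omega)},
\]
where $\mathsf o(\omega)$ and $\mathsf{cc}(\omega)$ count the open edges and the clusters of $\omega$. On $\mathbb Z^2$ and for $q\ge1$, Beffara and Duminil-Copin \cite{BDC12} proved that the model has a sharp phase transition at the self-dual point
\[
\psd=\frac{\sqrt q}{1+\sqrt q}.
\]
Duminil-Copin, Sidoravicius and Tassion \cite{DST17} proved that this transition is continuous for $q\le4$.

The self-dual FK$(q)$ planar map with $k$ edges is a pair $(M_k,\Omega_k)$, made of a rooted planar map and a subset of its edges, with law
\[
\PP\big((M_k,\Omega_k)=(\mathfrak m,\omega)\big)\;\propto\;\sqrt q^{\,\#\mathsf{loops}(\mathfrak m,\omega)}.
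\]
Here the loops are the interfaces between primal and dual clusters. Given $M_k$, the configuration $\Omega_k$ has law $\phi_{M_k,\psd}$. As $k\to\infty$ the pair converges locally to the \textbf{infinite FK$(q)$ map} $(M,\Omega)$ \cite{She16,Che17}. We call $\Omega$ the \textbf{native} configuration of $M$.

The pair $(M,\Omega)$ is by now well understood. Its exponents were found in \cite{BLR17,GMS19}. Exact partition functions were obtained by Berestycki and Da Silva \cite{BDS25} for $q<4$, and by Da Silva, Hu, Powell and Wong \cite{DHPW25} for $q=4$. Recent preprints \cite{OAI26a,OAI26b}, which we do not use, establish the convergence of the finite maps to Liouville quantum gravity. All of this concerns the single value $p=\psd$.

Away from that value, \cite[Theorem 1.4]{BDS25} shows that cluster perimeters have exponential tails for annealed finite maps whose weights lie below the self-dual ones. In that regime both colours decay, and there is no percolating phase. The direct counterpart of \cite{BDC12} is a different question: \emph{is $\psd$ the critical point of the random-cluster model on the graph $M$?}

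\medskip
Our main result answers this question. Write $\phi^0_{M,p}$ and $\phi^1_{M,p}$ for the free and wired random-cluster measures on $M$, with the same $q$ as the map. Let $\cC$ be the cluster of the root vertex $o$, and let $|\cC|$ be its number of edges.

\begin{Thm}[Quenched phase transition]
\label{thm:main}
Let $q\in[1,4]$. For almost every $M$ and all $p\in(0,1)$, the measures $\phi^0_{M,p}$ and $\phi^1_{M,p}$ are equal. Their common value $\phi_{M,p}$ has the following properties.
\begin{itemize}
\item[(i)] If $p<\psd$, there are $a=a(p,q)>0$ and $A=A(M,p,q)<\infty$ such that $\phi_{M,p}(|\cC|\ge m)\le A\mathrm e^{-am}$ for all $m\ge1$.
\item[(ii)] If $p=\psd$, then $\phi_{M,p}$-almost surely there is no infinite cluster.
\item[(iii)] If $p>\psd$, then $\phi_{M,p}$-almost surely there is exactly one infinite cluster.
\end{itemize}
\end{Thm}

Item (ii) follows quickly from known properties of $(M,\Omega)$, and the substance of the theorem lies in (i) and (iii). For $q=1$ we recover the threshold $1/2$ of M\'enard and Nolin \cite{MN14}. For the other integer values, consider the Potts model with Boltzmann weights $\exp(\beta\sum_{x\sim y}\one_{\{\sigma_x=\sigma_y\}})$.

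\begin{Cor}[Critical temperature of the Potts model]
\label{cor:potts}
Let $q\in\{2,3,4\}$. Almost surely, the $q$-state Potts model on the infinite FK$(q)$ map has a unique Gibbs measure if and only if $\beta\le\log(1+\sqrt q)$.
\end{Cor}

\noindent In the usual normalisation of the Ising model, this gives $\beta_c=\frac12\log(1+\sqrt2)$.

Our second result quantifies the transition.

\begin{Thm}[Power laws near the critical point]
\label{thm:power}
Let $q\in[1,4)$. There are constants $C,\kappa\in(0,\infty)$ such that, with $\varepsilon=|p-\psd|$,
\begin{align}
\EE\big[\phi_{M,p}(|\cC|\ge m)\big]&\le C\exp(-\varepsilon^{\kappa}m) &&\text{for } p<\psd \text{ and } m\ge1, \label{eq:sub}\\
\varepsilon^{\kappa}\le\EE\big[\phi_{M,p}(|\cC|=\infty)\big]&\le C\varepsilon^{1/\kappa} &&\text{for } p>\psd. \label{eq:super}
\end{align}
The upper bound in \eqref{eq:super} also holds for $q=4$.
\end{Thm}

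The lattice proofs do not carry over to $M$. The argument of \cite{BDC12} uses the symmetries of $\mathbb Z^2$ and its exact self-duality. The argument of \cite{DRT19} needs bounds which are uniform over the vertices. These cannot simply be replaced by averaged bounds, since the edges that matter for long connections may lie in atypical parts of the map.

Our strategy is to compare $\phi_{M,p}$ with a configuration which still has an annealed Markov property. For $t\in(0,1]$, let $\Omega_t$ be the \textbf{thinned} configuration, obtained by keeping each edge of $\Omega$ independently with probability $t$. When $q\ge1$ and $p<\psd$, it dominates $\phi^1_{M,p}$ for $t=p/\psd$. We prove that any amount of thinning destroys criticality.

\begin{Thm}[Thinning the native configuration]
\label{thm:thin}
Let $q\in(0,4]$. There is a constant $C$, and for each $t\in[1/2,1)$ there is $\alpha>0$, such that:
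\begin{itemize}
\item[(a)] the root edge belongs to a cluster of $\Omega_t$ with at least $m$ edges with probability at most $C\mathrm e^{-\alpha m}$;
\item[(b)] the dual of $\Omega_t$ almost surely has an infinite cluster, and the root face belongs to such a cluster with probability at least $\alpha$.
\end{itemize}
If $q<4$, one can take $\alpha=(1-t)^{C}$.
\end{Thm}

The mechanism is the following. The partition functions $F_\ell$ of native clusters with perimeter $\ell$ are the moments of a probability measure. Thinning replaces this measure, up to a dilation, by its free convolution with a semicircle law. By the asymptotics of \cite{BDS25,DHPW25}, the original resolvent has an infinite derivative at the end of its cut. The convolution therefore has a square-root edge, however small the semicircle is, as in the work of Biane \cite{Bia97}. From this edge we deduce that thinned clusters have exponential moments. A bound on the mean volume enclosed by a cluster then shows that only finitely many of them surround the root.

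The closest earlier work is that of Curien and Richier \cite{CR20}. They proved sharpness for bond percolation on bipartite Boltzmann maps in the dilute and generic phases, using peeling and cut-edges. For bipartite maps in the dense phase, the half-plane threshold is known to be $1$ \cite{Cur23}, which is consistent with Theorem~\ref{thm:thin}. The observation that percolation clusters of Boltzmann maps are again Boltzmann maps comes from \cite{BCM19,CR20}.

We stress that the cluster weight of the model must be the parameter of the map. The mismatched problem, for instance the Ising model on the uniform infinite planar map, remains open. We also do not treat $q>4$, where the map is tree-like \cite{Fen23}, and our exponent $\kappa$ is not optimal.

\medskip
The paper is organised as follows. Section~\ref{sec:prelim} collects the results that we quote and some preliminary lemmas. In Section~\ref{sec:native} we relate clusters in the infinite map to finite Boltzmann maps. In Section~\ref{sec:resolvent} we compute and analyse the resolvent of a thinned cluster. Section~\ref{sec:off} proves the main results, except for the upper bound in \eqref{eq:super}, which is proved in Section~\ref{sec:holder}.

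\section{Preliminaries}
\label{sec:prelim}

Throughout, $q\in(0,4]$ and
\[
n=\sqrt q,\qquad \theta=\frac1\pi\arccos\Big(\frac n2\Big)\in\Big[0,\frac12\Big),\qquad x_c=\frac1{\sqrt{8(n+2)}},\qquad \gamma=\frac1{2x_c}.
\]
The letters $c,C$ denote positive constants which depend only on $q$ and may change from line to line. We write $\re(\cdot)$ and $\rv(\cdot)$ for numbers of edges and vertices. Maps are rooted at a corner, which we identify with an oriented edge.

\subsection{The infinite FK map}

Let $\rho$ be the root edge of $M$. Its origin is $o$, and the root face lies to its right. We use the following facts from \cite{She16,Che17}; see also \cite[Section 2]{BDS25}. The map $M$ is one-ended, with vertices and faces of finite degree. The dual pair $(M^\dagger,\Omega^\dagger)$ has the same law as $(M,\Omega)$, with the roles of the root vertex and root face exchanged. The pair is encoded by a bi-infinite i.i.d.\ hamburger-cheeseburger word, whose positions are in bijection with the corners of $M$. Shifting the word moves the root, so the mass transport principle holds between oriented edges. The loops are finite, and correspond to the $\mathsf F$ symbols of the word.

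It follows that \emph{all clusters of $\Omega$ and $\Omega^\dagger$ are finite}. Indeed, the existence of an infinite cluster of a given colour is a shift-invariant event. It thus has probability $0$ or $1$, the same for both colours. But two infinite clusters of opposite colours would be separated by an infinite loop.

Let $D$ be a finite connected subgraph of $M$. Its \textbf{perimeter} is the degree of its unbounded face. Its \textbf{filling} $\overline D$ is the submap made of $D$ and everything in its bounded faces. Cutting $M$ along the contour of the unbounded face separates $\overline D$ from the \textbf{exterior} of $D$, which is an infinite map with a simple boundary.

\subsection{Random-cluster measures on a fixed map}

In this subsection $q\ge1$. We use the standard properties of $\phi^0_{M,p}$ and $\phi^1_{M,p}$ whose proofs do not require transitivity \cite{Gri06,GHM01}. These are the FKG inequality, monotonicity in $p$ and in the boundary conditions, and the following two facts.
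\begin{itemize}
\item If $\phi^1_{M,p}$ has no infinite cluster, then $\phi^0_{M,p}=\phi^1_{M,p}$.
\item The dual of $\phi^1_{M,p}$ is $\phi^0_{M^\dagger,p^*}$, where $\frac{p}{1-p}\cdot\frac{p^*}{1-p^*}=q$.
\end{itemize}

\begin{Lem}[The native configuration]
\label{lem:native}
Almost surely, the conditional law of $\Omega$ given $M$ equals both $\phi^0_{M,\psd}$ and $\phi^1_{M,\psd}$.
\end{Lem}

\begin{proof}
Let $\Lambda$ be the edge set of a ball around the root. Given $M_k$ and the restriction of $\Omega_k$ to $\Lambda^c$, the configuration in $\Lambda$ is a random-cluster model with the induced boundary condition. In the limit all clusters are finite, so this boundary condition is determined by a finite neighbourhood of the root. The same property therefore holds for $(M,\Omega)$.

Fix $M$ and an increasing event $A$ depending on finitely many edges. Reveal all the clusters which touch an edge of $\Lambda^c$. What remains is a free random-cluster model on a finite subgraph. As $\Lambda$ grows, this subgraph contains the support of $A$ with probability tending to $1$. Hence $\PP(\Omega\in A\mid M)\le\phi^0_{M,\psd}(A)$. The reverse inequality holds because the free boundary condition is the smallest one. Applying the same argument to $(M^\dagger,\Omega^\dagger)$ and taking duals gives the wired measure.
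\end{proof}

The next lemma is a standard form of sprinkling.

\begin{Lem}[Domination by thinning]
\label{lem:dom}
Let $p<\psd$ and $t=p/\psd$. Almost surely, the conditional law of $\Omega_t$ given $M$ stochastically dominates $\phi^1_{M,p}$.
\end{Lem}

\begin{proof}
Let $G$ be a finite graph. Under $\phi_{G,p}$, given the configuration $\xi$ off an edge $e$, this edge is open with probability $\pi_p(\xi)$. Here $\pi_p(\xi)=p$ if $\xi$ connects the endpoints of $e$, and $\pi_p(\xi)=p/(p+q(1-p))$ otherwise. Since $q\ge1$, this function is increasing in $\xi$, and $t\pi_{\psd}\ge\pi_p$.

Let $\omega$ have law $\phi_{G,\psd}$ and let $\eta\le\omega$ be its thinning. Then
\[
\PP(e\in\eta\mid\eta\text{ off }e)=t\,\EE[\pi_{\psd}(\omega)\mid\eta\text{ off }e]\ge t\pi_{\psd}(\eta)\ge\pi_p(\eta).
\]
By Holley's criterion, $\eta$ dominates $\phi_{G,p}$. We apply this along a wired exhaustion of $M$ and use Lemma~\ref{lem:native}.
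\end{proof}

\subsection{Boltzmann maps}

Let $\cM_\ell$ be the set of finite rooted planar maps whose root face, called the outer face, has degree $\ell$. The set $\cM_0$ contains only the vertex map. Given nonnegative weights $g=(g_k)_{k\ge1}$, let $w_g(D)$ be the product of $g_{\deg f}$ over the inner faces $f$ of $D$, and set
\[
F_\ell(g,u)=\sum_{D\in\cM_\ell}w_g(D)u^{\rv(D)},\qquad F_\ell(g)=F_\ell(g,1),\qquad U_g(y)=\sum_{k\ge1}g_ky^{k-1}.
\]
Removing the root edge gives Tutte's equation
\begin{equation}
\label{eq:tutte}
F_\ell(g)=\sum_{k\ge1}g_kF_{\ell+k-2}(g)+\sum_{i+j=\ell-2}F_i(g)F_j(g),\qquad\ell\ge1.
\end{equation}

We quote the enumeration of pointed maps from \cite{BDG04,BG12}; see also \cite[Section 6]{BBG12b}. Put $P_\ell(R,S)=[z^0](z+S+R/z)^\ell$ and
\[
\Phi_g(R,S)=\sum_{k\ge1}g_k\Big([z^{-1}](z+S+R/z)^{k-1},\;[z^{0}](z+S+R/z)^{k-1}\Big).
\]
Let $X_g(u)=(R_g(u),S_g(u))$ be the least solution in $[0,\infty]^2$ of
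\begin{equation}
\label{eq:BDG}
X=(u,0)+\Phi_g(X).
\end{equation}
Then $R_g$ and $S_g$ are power series in $u$ with nonnegative coefficients, and
\begin{equation}
\label{eq:pointed}
\partial_uF_\ell(g,u)=P_\ell(X_g(u)).
\end{equation}

Note that $R_g(u)\ge u$ and $S_g(u)\ge g_1$. Set $\gamma_g(u)=S_g(u)+2\sqrt{R_g(u)}$, which is strictly increasing as long as it is finite. The ratio $P_\ell(X_g(u))/\gamma_g(u)^\ell$ is the return probability at time $\ell$ of a lazy symmetric walk. For even $\ell$ it is at least $1/(\ell+1)$, by Cauchy--Schwarz. For odd $\ell$ we may start with a lazy step. Hence
\begin{equation}
\label{eq:Pbounds}
\frac{g_1}{\ell+1}\gamma_g(u)^{\ell-1}\le P_\ell(X_g(u))\le\gamma_g(u)^\ell.
\end{equation}
Integrating over $u\in[0,1]$ shows that, if $g_1>0$,
\begin{equation}
\label{eq:growth}
F_\ell(g)\le\gamma_g(1)^\ell\qquad\text{and}\qquad F_\ell(g)^{1/\ell}\to\gamma_g(1).
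\end{equation}

We will use the following criterion for exponential moments twice.

\begin{Lem}[Exponential moments]
\label{lem:stab}
Let $\delta\in(0,1/2]$ and $u\in[1/2,1]$. Suppose that $g_3\ge\delta$, and that $\gamma_g(u)$, $R_g'(u)$, $S_g'(u)$ and $U_g(\gamma_g(u)+\delta)$ are all at most $1/\delta$. Then, for an absolute constant $C$ and all $\ell\ge0$,
\[
\sum_{D\in\cM_\ell}w_g(D)\,u^{\rv(D)}(1+\delta^{C})^{\re(D)}\le(\gamma_g(u)+\delta)^\ell.
\]
\end{Lem}

\begin{proof}
For $s\ge1$ let $g^s_k=s^kg_k$, so that $s^{2\re(D)}w_g(D)=s^\ell w_{g^s}(D)$ on $\cM_\ell$. Write $X=X_g(u)$.

Both coordinates of $\Phi_{g^s}(R,S)$ are power series in $(R,S,s)$ with nonnegative coefficients. They are bounded by $s(1+\sqrt R)\,U_g(s(S+2\sqrt R))$. Hence they are at most $\delta^{-C}$ within distance $\delta^C$ of $(X,1)$. By positivity of the coefficients, the same is true of their first and second derivatives, after increasing $C$.

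Let $J$ be the Jacobian matrix of $\Phi_g$ at $X$. Differentiating \eqref{eq:BDG} gives $X'-JX'=(1,0)$. The vector $Y=X'+JX'$ has coordinates in $[0,2/\delta]$. Moreover, coordinatewise,
\[
Y-JY=(1,0)+J(1,0)\ge(1,2g_3)\ge(\delta,\delta).
\]
Let $h$ be a large enough power of $\delta$, and let $s=1+h^2$. By Taylor's formula,
\[
(u,0)+\Phi_{g^s}(X+hY)\le X+hJY+\delta^{-C}h^2(1,1)\le X+hY.
\]
Therefore $X_{g^s}(u)\le X+hY$, and so $s\gamma_{g^s}(u)\le\gamma_g(u)+\delta$. To conclude, note that $F_\ell(g^s,u)\le\partial_uF_\ell(g^s,u)\le\gamma_{g^s}(u)^\ell$.
\end{proof}

\subsection{Discs and the gasket decomposition}

A \textbf{disc} of perimeter $\ell$ is a map in $\cM_\ell$ together with a set of open edges containing every edge incident to the outer face. The filling of a native cluster is a disc. We give a disc $\dd$ the weight
\[
Z(\dd)=x_c^{2\re(\dd)-\ell}\,n^{\#\mathsf{loops}(\dd)-1},
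\]
and we let $F_\ell$ be the total weight of the discs of perimeter $\ell$. The two exponents count the triangles of the Tutte map and the loops which lie inside the boundary. Thus $F_\ell$ is the partition function of the fully packed loop-$O(n)$ model on triangulations. By \cite[Corollary 1.2]{BDS25} and \cite[Theorem 1.4]{DHPW25},
\begin{equation}
\label{eq:asymp}
f_\ell:=\gamma^{-\ell}F_\ell\sim
\begin{cases}
c\,\ell^{\theta-2}&\text{if }q<4,\\
c\,\ell^{-2}\log\ell&\text{if }q=4.
\end{cases}
\end{equation}

The \textbf{gasket} of a disc is the open cluster of its boundary. Each inner face of degree $k$ of the gasket contains a loop. This loop crosses a ring of $k$ primal and $j\ge0$ dual triangles, and surrounds a dual disc of perimeter $j$. Hence \cite{BBG12a} the discs with gasket $D$ have total weight $w_g(D)$, where from now on
\begin{equation}
\label{eq:g}
g_k=n\sum_{j\ge0}\binom{k+j-1}{j}x_c^{k+j}F_j=n\gamma^{-k}\sum_{j\ge0}\nu_k(j)f_j,\qquad\nu_k(j)=\binom{k+j-1}{j}2^{-k-j}.
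\end{equation}
In particular $F_\ell=F_\ell(g)$. By \eqref{eq:growth}, $\gamma_g(1)=\gamma$ and $f_\ell\le1$. Since $\nu_k$ is a probability measure with mean $k$, we get from \eqref{eq:asymp} that
\begin{equation}
\label{eq:gbounds}
c\,k^{-2}\gamma^{-k}\le g_k\le2\gamma^{-k}.
\end{equation}
Finally, divide \eqref{eq:tutte} by $F_\ell$ and let $\ell\to\infty$. Fatou's lemma and \eqref{eq:asymp} give
\begin{equation}
\label{eq:mass}
\sum_{k\ge1}g_k\gamma^{k-2}+2\gamma^{-2}\sum_{i\ge0}f_i\le1.
\end{equation}

\section{Clusters of the infinite map and the partition function}
\label{sec:native}

In this section we reduce estimates on the infinite map to estimates on finite Boltzmann maps.

\subsection{The Markov property of typical clusters}

Let $t\in(0,1]$. We only consider clusters of $\Omega_t$ with at least one edge. Their \textbf{intensity measure} $\bI_t$ is the law of the cluster $K$ of $\rho$, together with the decorated map around it, restricted to $\{\rho\in\Omega_t\}$ and weighted by $1/(2\re(K))$. By mass transport, for any function $\Psi\ge0$ of a cluster and an oriented edge in the decorated map,
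\begin{equation}
\label{eq:MT}
\EE\Big[\sum_K\Psi(K,\rho)\Big]=\bI_t\Big[\sum_{a}\Psi(K,a)\Big],
\end{equation}
where $a$ runs over oriented edges. Under $\bI_t$ we root the filling and the exterior at a uniform point of their common boundary.

Let $\rb(\dd)$ be the number of distinct edges incident to the outer face of $\dd$, and set
\[
T_k=\sum_{\dd\text{ of perimeter }k}Z(\dd)\,t^{\rb(\dd)}.
\]

\begin{Prop}[Markov property]
\label{prop:markov}
Under $\bI_t$, condition on the perimeter $k$ and on the exterior, decorated with both $\Omega$ and $\Omega_t$. Then the filling, decorated with $\Omega$, equals $\dd$ with probability $Z(\dd)t^{\rb(\dd)}/T_k$.

Moreover, the $\bI_1$-mass of a given filling $\dd$ of perimeter $\ell$ is $H_\ell Z(\dd)$, where
\begin{equation}
\label{eq:H}
H_\ell\le C\gamma^{-\ell}\ell^{-1/2-c}.
\end{equation}
\end{Prop}

\begin{proof}
For $t=1$ we use the skeleton decomposition of \cite[Sections 3.1 and 3.2]{BDS25}, which is combinatorial and does not depend on $q$. Native clusters correspond to $\mathsf F$ symbols matched to an $\mathsf h$. The word between the two matched letters decomposes uniquely as
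\[
\mathsf h\;r(\ell)\,s(\ell)\cdots r(1)\,s(1)\,r(0)\;\mathsf F .
\]
Each $s(i)$ is an $\mathsf h$, an $\mathsf H$ or an $\mathsf F$-excursion of type $\mathsf c$. Each $r(i)$ is a possibly empty word in $\mathsf c$, $\mathsf C$ and $\mathsf F$-excursions of type $\mathsf h$. The skeleton $s(\ell)\cdots s(1)$ encodes the filling $\dd$, which can be any disc of perimeter $\ell$. The product of the probabilities of its letters is $x_c^\ell Z(\dd)$.

Each $s(i)$ contributes exactly one boundary triangle to the exterior. The exterior is therefore determined by $\ell$, the words $r(i)$ and the letters outside the excursion. The constraint on the $r(i)$ is that they leave no unconsumed cheeseburger, and this does not involve the skeleton. Since the letters are independent, we obtain the product form.

The quantity $H_\ell F_\ell$ is proportional to the probability that a typical cluster has perimeter $\ell$. This is asymptotic to $c\,\ell^{2\theta-3}$ for $q<4$ \cite[Theorem 1.3]{BDS25}, and to $c\,\ell^{-3}\log^2\ell$ for $q=4$ \cite[Theorem 1.3]{DHPW25}. As $\theta<1/2$, we deduce \eqref{eq:H} from \eqref{eq:asymp}.

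Now let $t<1$. By \eqref{eq:MT}, $\bI_t$ is obtained by sampling a native cluster $D$ from $\bI_1$, thinning, and summing over the clusters $K\subset D$. A disc $\dd\subset\overline D$ is the filling of such a $K$ exactly when three conditions hold:
\begin{itemize}
\item its boundary is connected in $\Omega$ to that of $\overline D$;
\item no edge of $\Omega_t$ outside $\dd$ touches its boundary;
\item its $\rb(\dd)$ boundary edges are kept in the thinning.
\end{itemize}
The first two conditions concern only the exterior of $\dd$. Replace $\dd$ by any other disc $\dd'$ of the same perimeter. This changes neither that exterior nor the perimeter of $D$. It multiplies $Z(\overline D)$ by $Z(\dd')/Z(\dd)$, because each triangle and each loop lies on one side of the open boundary of $\dd$. The claim follows.
\end{proof}

\subsection{Volume estimates}

Let $\bB$ be the measure on finite rooted maps with at least one edge which gives $D$ the product of $g_{\deg f}$ over \emph{all} its faces. Opening the root edge into a face of degree $2$ injects these maps into $\cM_2$. This operation adds one edge and turns $\bB$ into $w_g$. In particular, $\bB$ is finite.

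\begin{Lem}[Size of the gasket]
\label{lem:gasket}
For all $\ell,N\ge1$,
\[
\sum_{D\in\cM_\ell}w_g(D)\,\re(D)\le C\gamma^\ell\ell^{-1/2}\qquad\text{and}\qquad\bB\big[\re(D)\one_{\{\re(D)>N\}}\big]\le CN^{-1/3}.
\]
\end{Lem}

\begin{proof}
We first prove both bounds with $\rv(D)$ in place of $\re(D)$. The first one is then \eqref{eq:pointed} at $u=1$, together with the usual bound on return probabilities.

For the second, let $s>0$ be small. By \eqref{eq:pointed} and \eqref{eq:Pbounds},
\[
f_\ell\le s+\big(\gamma_g(1-s)/\gamma\big)^\ell .
\]
By \eqref{eq:asymp} there is $\ell\ge cs^{-1/2}$ with $f_\ell\ge2s$. Hence $\gamma-\gamma_g(1-s)\le Cs^{1/2}\log(1/s)\le Cs^{1/3}$. Both $R_g$ and $S_g$ are increasing, so their increments over $[1-s,1]$ obey the same bound. Thus
\[
\sum_{D\in\cM_2}w_g(D)\,\rv(D)\big(1-(1-s)^{\rv(D)-1}\big)=P_2(X_g(1))-P_2(X_g(1-s))\le Cs^{1/3},
\]
and we take $s=1/N$.

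To pass to edges, we apply Lemma~\ref{lem:stab} with $u=1/2$ and a small fixed $\delta$. This is possible because $\gamma_g(1/2)<\gamma$ and $U_g$ converges on $[0,\gamma)$ by \eqref{eq:gbounds}. We obtain $\lambda>1$ and $\gamma_1<\gamma$ such that $\sum_{D\in\cM_\ell}w_g(D)2^{-\rv(D)}\lambda^{\re(D)}\le\gamma_1^\ell$. With $A=2\log2/\log\lambda$, this gives
\[
\sum_{D\in\cM_\ell}w_g(D)\,\lambda^{\re(D)/2}\,\one_{\{\re(D)>A\rv(D)\}}\le\gamma_1^\ell .
\]
So the maps with $\re(D)>A\rv(D)$ satisfy both bounds. The other maps are covered by the bounds for vertices.
\end{proof}

The next bound concerns the whole disc. Its proof is in the spirit of the random walk interpretation of pointed loop-$O(n)$ maps in \cite{Bud18}.

\begin{Lem}[Mean volume of a disc]
\label{lem:volume}
For all $\ell\ge0$,
\[
F^\bullet_\ell:=\sum_{\dd\text{ of perimeter }\ell}Z(\dd)\,(\re(\dd)+1)\le\gamma^\ell .
\]
\end{Lem}

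\begin{proof}
By a \textbf{point} of a disc we mean a vertex or an inner face. There are $\re(\dd)+1$ of them, by Euler's formula. A point is either a vertex of the gasket or a point of one of the dual discs in its faces. Marking a point in \eqref{eq:tutte} and \eqref{eq:g} gives $F^\bullet_0=1$ and, for $\ell\ge1$,
\[
F^\bullet_\ell=\sum_{k\ge1}g_kF^\bullet_{\ell+k-2}+\sum_{k\ge1}\Big(n\gamma^{-k}\sum_{j\ge0}\nu_k(j)\gamma^{-j}F^\bullet_j\Big)F_{\ell+k-2}+2\sum_{i+j=\ell-2}F_iF^\bullet_j .
\]
In this decomposition, the pointed disc on the right has fewer edges than the one on the left. By induction on a cutoff for the number of edges, it suffices to check that the right-hand side is at most $\gamma^\ell$ when each $F^\bullet_j$ is replaced by $\gamma^j$. After this substitution and division by $\gamma^\ell$, it equals
\[
\sum_{k\ge1}g_k\gamma^{k-2}+n\gamma^{-2}\sum_{i\ge\ell-1}f_i+2\gamma^{-2}\sum_{i\le\ell-2}f_i .
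\]
Since $n\le2$, this is at most $1$ by \eqref{eq:mass}.
\end{proof}

\subsection{From Boltzmann maps to the infinite map}

Let $\bB_t$ be the measure $\bB$, where the map $D$ is equipped with a Bernoulli bond percolation $\eta$ of parameter $t$. On the event $\{\rho\in\Omega\}$, let $D_\rho$ be the native cluster of $\rho$. We view it as a map on the sphere, rooted at $\rho$ and equipped with $\eta=\Omega_t\cap D_\rho$.

\begin{Prop}[Transfer of rare events]
\label{prop:transfer}
For all $t\in(0,1]$ and every set $\cE$ of percolated rooted maps,
\[
\PP(\rho\in\Omega,\;D_\rho\in\cE)\le C\,\bB_t(\cE)^{c}.
\]
\end{Prop}

\begin{proof}
Let $\pi(D,a)$ be the probability that $D$, percolated and rerooted at the oriented edge $a$, belongs to $\cE$. By \eqref{eq:MT} and Proposition~\ref{prop:markov}, the left-hand side equals
\[
\sum_{\ell\ge1}H_\ell\sum_{D\in\cM_\ell}w_g(D)\sum_a\pi(D,a).
\]
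Fix $L,N\ge1$. By \eqref{eq:H} and Lemma~\ref{lem:gasket}, the terms with $\ell>L$ contribute at most $CL^{-c}$.

For $\ell\le L$ we have $H_\ell\le CL^2g_\ell$ by \eqref{eq:gbounds}, and $g_\ell w_g(D)=\bB(D)$. Exchanging the roles of the root and of $a$, we see that these terms contribute at most
\[
CL^2\,\bB_t[2\re(D)\one_\cE]\le CL^2\big(N\bB_t(\cE)+N^{-1/3}\big),
\]
where we used Lemma~\ref{lem:gasket} again. We may assume $0<\bB_t(\cE)\le1$, and we take $N=\bB_t(\cE)^{-3/4}$ and $L=\bB_t(\cE)^{-1/10}$.
\end{proof}

\section{The resolvent of a thinned cluster}
\label{sec:resolvent}

Fix $t\in[1/2,1)$ and put $\sigma=(1-t)/t\le1$. Consider the \textbf{resolvent}
\[
W(w)=\sum_{\ell\ge0}\frac{F_\ell}{w^{\ell+1}},\qquad|w|\ge\gamma .
\]
By \eqref{eq:asymp} we have $\sum_\ell\ell f_\ell=\infty$. Hence $-W'$ decreases from $+\infty$ to $0$ on $(\gamma,\infty)$, and there is a unique $w_*$ such that
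\begin{equation}
\label{eq:wstar}
\sigma W'(w_*)=-1,\qquad\delta:=\frac{w_*-\gamma}2>0 .
\end{equation}
The whole argument rests on the fact that $w_*$ lies \emph{strictly} beyond $\gamma$ for every $t<1$.

Since $f_\ell\le1$, we have $|W'(w_*)|\le(2\delta)^{-2}$, so $\delta\le1/2$. Multiplicative constants can therefore be absorbed into powers of $\delta$. If $q<4$, then \eqref{eq:asymp} gives $|W'(w_*)|\ge c\delta^{-\theta}$, so that
\begin{equation}
\label{eq:deltapoly}
\delta\ge c\,(1-t)^{1/\theta}.
\end{equation}

Our aim in this section is the following. Let $T^\bullet_k$ be defined like $T_k$, with an extra factor $\re(\dd)+1$.

\begin{Prop}[Thinned clusters]
\label{prop:thinned}
Let $K$ be the $\eta$-cluster of the root edge. For all $m\ge1$,
\begin{equation}
\label{eq:Btail}
\bB_t(\text{the root edge is in }\eta\text{ and }\re(K)\ge m)\le C\exp(-\delta^Cm).
\end{equation}
Moreover, for all $k\ge1$ and $s\in(0,1]$,
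\begin{equation}
\label{eq:Vk}
V_k:=T^\bullet_k/T_k\le\delta^{-C}s^{-3}k\,\mathrm e^{sk}.
\end{equation}
\end{Prop}

\paragraph{Step 1: Thinned clusters are Boltzmann maps.}
Consider all the ways to fill a polygon with $k$ labelled sides by a planar map with at least one inner face. Give a weight $g_{\deg f}$ to each inner face $f$, and a weight $1-t$ to each inner edge having an endpoint on the polygon. Let $\hat g_k\ge g_k$ be the total weight, and set $\tg_k=t^{k/2}\hat g_k$.

A percolated map with a distinguished cluster $K$ is obtained by filling each face of $K$ in this way. The edges of $K$ must be open, the other edges touching $K$ must be closed, and the remaining edges are unconstrained. So under $\bB_t$, the cluster of an open root edge equals $K$ with mass
\begin{equation}
\label{eq:Kweight}
t^{\re(K)}\prod_{f}\hat g_{\deg f}=\prod_f\tg_{\deg f},
\end{equation}
where $f$ runs over all the faces of $K$.

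Similarly, $T_\ell=\sum_{D\in\cM_\ell}w_g(D)t^{\rb(D)}$ is the weight of the percolated maps in $\cM_\ell$ whose boundary is open. Decomposing according to the cluster of the boundary gives
\begin{equation}
\label{eq:TF}
T_\ell=t^{\ell/2}F_\ell(\tg).
\end{equation}
We have no useful formula for $\tg$. We will instead compute $T_\ell$, and then recover what we need about $\tg$ from \eqref{eq:TF}.

\paragraph{Step 2: Free convolution.}
For $D\in\cM_\ell$, the difference $\ell-\rb(D)$ is the number of edges with both sides on the outer face. We call these edges bridges. Since $1/t=1+\sigma$, the quantity $t^{-\ell}T_\ell$ counts maps with a set of marked bridges, with weight $\sigma$ per mark. Let
\[
B(y)=\sum_{\ell\ge0}\frac{t^{-\ell}T_\ell}{y^{\ell+1}} .
\]
Remove the marked bridges, and let $j$ be the perimeter of the piece containing the root corner. Its contour has $j+1$ slots, since the root corner is split in two when $j\ge1$. Each slot carries a sequence of marked bridges, and each of them leads to a structure of the same kind. Therefore
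\begin{equation}
\label{eq:subord}
B(y)=\sum_{j\ge0}\frac{F_j}{y^{j+1}}\Big(\sum_{i\ge0}\big(\sigma B(y)/y\big)^i\Big)^{j+1}=W\big(y-\sigma B(y)\big).
\end{equation}
This is the equation for free convolution with a semicircle law of variance $\sigma$.

The recursion has nonnegative coefficients, so for $y>0$ the value $B(y)$ is its least solution in $[0,\infty]$. Put $\psi(w)=w+\sigma W(w)$. Finite solutions correspond, through $w=y-\sigma B$, to solutions $w\ge\gamma$ of $\psi(w)=y$. The least $B$ corresponds to the largest $w$. By \eqref{eq:wstar}, the strictly convex function $\psi$ has its minimum $y_*=\psi(w_*)$ at $w_*$. We conclude that
\begin{equation}
\label{eq:param}
B(\psi(w))=W(w),\qquad w\ge w_* .
\end{equation}
Note that $y_*\le\gamma+1+W(\gamma)\le C$.

\paragraph{Step 3: The square-root edge.}
On the complex disc of radius $\delta$ around $w_*$ we have $|W|\le1/\delta$. Comparing series term by term, $\psi''(w_*)\ge2\sigma|W'(w_*)|/w_*\ge c$. By Cauchy's estimates we can write $\psi(w)-y_*=(w-w_*)^2Q(w)$, where $|Q-Q(w_*)|\le Q(w_*)/2$ on a disc of radius $\delta^C$.

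The function $\xi(w)=(w-w_*)\sqrt{Q(w)}$ is holomorphic there, with $c\le\xi'(w_*)\le\delta^{-C}$. Using Cauchy's estimate for $\xi''$, it has a holomorphic inverse on a disc of radius $\delta^C$ around $0$. By \eqref{eq:param},
\[
B(y)=W\circ\xi^{-1}\big(\sqrt{y-y_*}\big),\qquad y_*<y<y_*+\delta^C .
\]
The function $W\circ\xi^{-1}$ has real Taylor coefficients and is bounded by $1/\delta$. Its derivative at $0$ is $-1/(\sigma\xi'(w_*))$, which has modulus at least $\delta^C$.

By \eqref{eq:TF}, the resolvent of $\tg$ is
\[
\widetilde W(y):=\sum_{\ell\ge0}\frac{F_\ell(\tg)}{y^{\ell+1}}=t^{-1/2}B(t^{-1/2}y).
\]
It converges for $y>\tgam:=\sqrt t\,y_*$. Splitting $W\circ\xi^{-1}$ into even and odd parts, we find $r=\delta^C$ such that
\begin{equation}
\label{eq:edge}
\widetilde W(y)=a(y)+b(y)\sqrt{y-\tgam},\qquad\tgam<y<\tgam+r .
\end{equation}
Here $a$ and $b$ are holomorphic on the disc of radius $r$ around $\tgam$ and real on the real axis, with $|a|\le\delta^{-C}$ and $|b(\tgam)|\ge\delta^C$. In particular $\widetilde W$ is singular at $\tgam$, and \eqref{eq:growth} shows that $\tgam=\gamma_{\tg}(1)$.

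\paragraph{Step 4: The weights $\tg$ are subcritical.}
Write $(R,S)=X_{\tg}$ and $\gamma_\pm(u)=S(u)\pm2\sqrt{R(u)}$. The numbers $P_\ell(R(u),S(u))$ are the moments of the arcsine law on $[\gamma_-(u),\gamma_+(u)]$. By \eqref{eq:pointed}, the $F_\ell(\tg)$ are thus the moments of an atomless probability measure $\mu$ on $[-\tgam,\tgam]$, and
\[
\widetilde W(y)=\int\frac{\mu(\mathrm dx)}{y-x}=\int_0^1\frac{\mathrm du}{\sqrt{(y-\gamma_+(u))(y-\gamma_-(u))}},\qquad y>\tgam .
\]
Since $y-\gamma_-(u)\ge2\sqrt{R(1)}\ge2$, we have
\[
|\widetilde W'(y)|\le\int_0^1(y-\gamma_+(u))^{-3/2}\,\mathrm du .
\]
Fix $u_0<1$ and let $h=S'(u_0)+R'(u_0)/\sqrt{R(1)}$. For $u\in[u_0,1)$ we have $\gamma_+'(u)\ge h$, so $\tgam-\gamma_+(u)\ge h(1-u)$. It follows that
\[
|\widetilde W'(y)|\le\frac2{h\sqrt{y-\tgam}}+O(1)\qquad\text{as }y\downarrow\tgam .
\]
Comparing with \eqref{eq:edge} gives $h\le4/|b(\tgam)|$. Letting $u_0\to1$, we obtain
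\begin{equation}
\label{eq:subcrit}
R'(1)+S'(1)\le\delta^{-C}.
\end{equation}

\paragraph{Step 5: The series $U_{\tg}$ converges beyond the cut.}
Write $U=U_{\tg}$. By \eqref{eq:tutte}, both $\sum_k\tg_kF_{k-1}(\tg)$ and $\sum_k\tg_kF_k(\tg)$ are finite. Together with \eqref{eq:growth}, this shows that $U$ has radius of convergence at least $\tgam\ge2$. It also shows that $\int U(|x|)\,\mu(\mathrm dx)<\infty$, if we use $|x|^{k-1}\le1+x^k$ for even $k$. We may therefore rewrite \eqref{eq:tutte} as
\[
\int x^{\ell-1}(x-U(x))\,\mu(\mathrm dx)=\sum_{i+j=\ell-2}F_i(\tg)F_j(\tg),\qquad\ell\ge1 .
\]
Multiplying by $y^{-\ell}$, summing, and continuing analytically, we get
\[
\int\frac{x-U(x)}{y-x}\,\mu(\mathrm dx)=\widetilde W(y)^2,\qquad y\in\mathbb C\setminus[-\tgam,\tgam].
\]

By \eqref{eq:edge}, for $x\in(\tgam-r,\tgam)$ we have $\widetilde W(x+i0)=a(x)+ib(x)\sqrt{\tgam-x}$. By Stieltjes inversion, the measures $\mu$ and $(x-U(x))\mu(\mathrm dx)$ have respective densities
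\[
-\frac1\pi\,b(x)\sqrt{\tgam-x}\qquad\text{and}\qquad-\frac2\pi\,a(x)b(x)\sqrt{\tgam-x}
\]
on this interval. The zeros of $b$ are isolated, so $U(x)=x-2a(x)$ there. Thus $U$ continues analytically along $[0,\tgam+r)$. Its coefficients are nonnegative, so by the Vivanti--Pringsheim theorem its radius of convergence is at least $\tgam+r$. Moreover,
\begin{equation}
\label{eq:Ubound}
U(\tgam+r/2)\le\delta^{-C}.
\end{equation}

\paragraph{Conclusion.} We can now prove the two estimates.

\begin{proof}[Proof of Proposition~\ref{prop:thinned}]
We have $\tg_1,\tg_3\ge c$. By \eqref{eq:subcrit} and \eqref{eq:Ubound}, Lemma~\ref{lem:stab} applies to $\tg$, with $u=1$ and with $\delta^C$ in place of $\delta$. For $\ell=2$ it gives
\[
\sum_{K\in\cM_2}w_{\tg}(K)(1+\delta^C)^{\re(K)}\le C .
\]
Opening the root edge and using \eqref{eq:Kweight}, we obtain \eqref{eq:Btail}.

For \eqref{eq:Vk}, define $B^\bullet$ and $W^\bullet$ like $B$ and $W$, using $T^\bullet_\ell$ and $F^\bullet_\ell$. Removing the marked bridges partitions the points of a disc among the pieces. Marking a point in \eqref{eq:subord} thus gives the recursion
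\[
B^\bullet(y)=W^\bullet(w)+\sigma|W'(w)|\,B^\bullet(y),\qquad y=\psi(w),\quad w>w_*,
\]
of which $B^\bullet(y)$ is again the least solution. Take $w=w_*+h$ with $h\in(0,1/2]$. Then $W^\bullet(w)\le1/h$ by Lemma~\ref{lem:volume}. Also $\sigma|W'(w)|\le(w_*/w)^2\le1-ch$, and $y\le y_*+h$. Hence $B^\bullet(y)\le Ch^{-2}$, and
\[
t^{-k/2}T^\bullet_k\le Ch^{-2}(\tgam+h)^k .
\]

On the other hand, \eqref{eq:subcrit} gives $\gamma_{\tg}(1-h)\ge\tgam-\delta^{-C}h$. Integrating \eqref{eq:pointed} over $[1-h,1]$ and using \eqref{eq:Pbounds}, we find that for $h\le\delta^C$,
\[
t^{-k/2}T_k=F_k(\tg)\ge\frac{ch}{k}\,(\tgam-\delta^{-C}h)^{k-1}.
\]
We divide these two bounds, and take $h$ to be $s$ times a large enough power of $\delta$.
\end{proof}

\section{Exponential decay and percolation away from the self-dual point}
\label{sec:off}

We first return to the thinned configuration in the infinite map.

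\begin{proof}[Proof of Theorem~\ref{thm:thin}]
We prove both claims with $\alpha=\delta^C$, where $\delta$ is given by \eqref{eq:wstar}. The last assertion then follows from \eqref{eq:deltapoly}. Part (a) is the combination of \eqref{eq:Btail} and Proposition~\ref{prop:transfer}. In particular, all clusters of $\Omega_t$ are finite.

For (b), let $d_k$ be the $\bI_t$-mass of the clusters of perimeter $k$. Such a cluster has at least $k/2$ edges. So by (a), $d_k\le C\mathrm e^{-2sk}$ for some $s=\delta^C$. By \eqref{eq:MT} and Proposition~\ref{prop:markov}, the expected number of clusters of perimeter $k$ whose filling contains $\rho$ is at most $2d_kV_k$. By \eqref{eq:Vk},
\begin{equation}
\label{eq:nest}
2d_kV_k\le\delta^{-C}k\,\mathrm e^{-sk}.
\end{equation}
This is summable. Almost surely, therefore, every edge lies in finitely many fillings.

Call a cluster \textbf{maximal} if it lies in the unbounded face of every other cluster. Call a face of $M$ \textbf{exposed} if it lies in the unbounded face of every cluster. We have just shown that every filling is contained in that of a maximal cluster. The faces of $M$ along the outer side of a maximal cluster are exposed. The dual cluster of an exposed face is infinite, since a finite dual cluster is surrounded by a cycle of $\Omega_t$. This proves that there is almost surely an infinite dual cluster.

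Let $\pi$ be the probability that the root face is exposed, and let $d'_k\le d_k$ be the $\bI_t$-mass of the maximal clusters of perimeter $k$. Each maximal cluster has an oriented edge with an exposed face on its right. So \eqref{eq:MT} gives $\sum_kd'_k\le\pi$.

If the root face is not exposed, then $\rho$ lies in the filling of a maximal cluster. Being maximal is a property of the exterior, so Proposition~\ref{prop:markov} yields
\[
1-\pi\le\sum_{k\ge1}2d'_kV_k\le2\pi\max_{k\le m}V_k+\sum_{k>m}2d_kV_k
\]
for every $m\ge1$. By \eqref{eq:nest}, the last sum is at most $1/2$ for some $m\le\delta^{-C}$. For this $m$, applying \eqref{eq:Vk} with $1/m$ in place of $s$ shows that the maximum is at most $\delta^{-C}$. Hence $\pi\ge\delta^C$.
\end{proof}

We now deduce the results on the random-cluster model. From here on, $q\in[1,4]$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By monotonicity in $p$, it suffices to prove the decay in (i) and the existence in (iii) for countably many values of $p$ close to $\psd$.

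\paragraph{Below the self-dual point.}
Let $p\in[\psd/2,\psd)$ and $t=p/\psd$. Under $\phi^1_{M,p}$ the root edge is open with probability at least $p/q\ge1/16$. By the FKG inequality, Lemma~\ref{lem:dom} and Theorem~\ref{thm:thin}(a),
\begin{equation}
\label{eq:subfinal}
\EE\big[\phi^1_{M,p}(|\cC|\ge m)\big]\le16\,\EE\big[\phi^1_{M,p}(\rho\text{ open},\,|\cC|\ge m)\big]\le C\mathrm e^{-\alpha m}.
\end{equation}
Thus $\sum_m\mathrm e^{\alpha m/2}\phi^1_{M,p}(|\cC|\ge m)$ has finite expectation, and is almost surely finite. This gives (i).

\paragraph{At the self-dual point.}
Item (ii) follows from Lemma~\ref{lem:native}, since native clusters are finite. Hence the wired measure has no infinite cluster for any $p\le\psd$, and $\phi^0_{M,p}=\phi^1_{M,p}$ for all these $p$. The same is true on $M^\dagger$. By duality, $\phi^0_{M,p}=\phi^1_{M,p}$ also for all $p\ge\psd$.

\paragraph{Above the self-dual point.}
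Let $p>\psd$ be such that $t=p^*/\psd\ge1/2$. By Lemma~\ref{lem:dom} and duality, $\phi^0_{M^\dagger,p}$ dominates the conditional law of the dual of $\Omega_t$. Recall that $M^\dagger$ has the law of $M$. By Theorem~\ref{thm:thin}(b), for almost every $M$ there is $\phi_{M,p}$-almost surely an infinite cluster, and
\begin{equation}
\label{eq:superfinal}
\EE\big[\phi_{M,p}(|\cC|=\infty)\big]\ge\alpha .
\end{equation}
For every $p>\psd$, all dual clusters are finite. Every finite set is therefore surrounded by an open cycle, and the infinite cluster is unique.
\end{proof}

Corollary~\ref{cor:potts} follows, because the Potts model has a unique Gibbs measure if and only if the wired random-cluster measure with $p=1-\mathrm e^{-\beta}$ has no infinite cluster \cite[Section 6]{GHM01}.

For $q<4$ we may take $\alpha=(1-t)^C$ in \eqref{eq:subfinal} and \eqref{eq:superfinal}, and in both cases $1-t\ge c\varepsilon$. Since $\varepsilon\le2/3$, constants can be absorbed by increasing $\kappa$, and the remaining values of $p$ are covered by monotonicity. This proves \eqref{eq:sub} and the lower bound in \eqref{eq:super}.

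\section{H\"older continuity at the self-dual point}
\label{sec:holder}

It remains to prove the upper bound in \eqref{eq:super}, for $q\in[1,4]$. The idea is that a change of $p$ by $\varepsilon$ is barely felt in a filled native cluster with at most $1/\varepsilon$ edges.

Let $D_1$ be the native cluster of $o$. Let $D_2$ be the dual cluster which immediately surrounds $D_1$, and let $D_3$ be the primal cluster which immediately surrounds $D_2$. Write $A_i=\re(\overline{D_i})$.

\begin{Lem}[Size of the first three fillings]
\label{lem:three}
For all $N\ge1$, we have $\PP(\rho\in\Omega,\,A_3>N)\le CN^{-c}$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:gasket} and Proposition~\ref{prop:transfer}, $\PP(\rho\in\Omega,\,\re(D_1)>m)\le Cm^{-c}$. By Proposition~\ref{prop:markov}, Markov's inequality and Lemma~\ref{lem:volume},
\[
\PP(\rho\in\Omega,\;\re(D_1)\le m,\;A_1>N)\le\sum_{\ell\le2m}2m\,H_\ell\,\frac{F^\bullet_\ell}N\le\frac{Cm^2}N .
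\]
Take $m=N^{1/3}$. The variable $A_1$ is increasing in $\Omega$, and $\PP(\rho\in\Omega\mid M)\ge1/3$. So the FKG inequality gives
\begin{equation}
\label{eq:A1}
\PP(A_1>N)\le CN^{-c_0}
\end{equation}
for some $c_0>0$. By self-duality, the same bound holds for the filling of the dual cluster of the root face.

Suppose that $\rho\in\Omega$. Then $\rho$ is an edge of $D_1$, and some oriented edge of $D_1$ has a face of $D_2$ on its right. Likewise, the dual of $\rho$ is an edge of $\overline{D_2}$, and some oriented edge whose dual is in $D_2$ has its origin in $D_3$. Send a unit mass from $\rho$, spread evenly over the edges of the first kind, or of the second kind. By mass transport and \eqref{eq:A1},
\begin{align*}
\PP(\rho\in\Omega,\;A_1\le N_1,\;A_2>N_2)&\le CN_1N_2^{-c_0},\\
\PP(\rho\in\Omega,\;A_2\le N_2,\;A_3>N)&\le CN_2N^{-c_0}.
\end{align*}
We take $N_2=N^{c_0/2}$ and $N_1=N_2^{c_0/2}$, and add the bound \eqref{eq:A1} for $\PP(A_1>N_1)$.
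\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:power}]
Let $p=\psd+\varepsilon$, where we may assume that $\varepsilon$ is small, and let $N=\lfloor1/\varepsilon\rfloor$. Consider the fillings of primal native clusters which contain $\rho$ and have at most $N$ edges. They are nested. Let $\cE$ be the event that there is at least one, and on $\cE$ let $\Delta$ be the largest. Write $\phi^1_{\Delta,p}$ for the random-cluster measure on $\Delta$ conditioned on its boundary edges being open.

Given $M$, the event that $\Delta$ is a given submap does not depend on the state of the non-boundary edges of that submap. Hence, given $M$ and $\Delta$, the restriction of $\Omega$ to $\Delta$ has law $\phi^1_{\Delta,\psd}$. The density of $\phi^1_{\Delta,p}$ with respect to this law is at most $(1+C\varepsilon)^N\le C$. Using the FKG inequality twice, we find that on $\cE$,
\[
\phi_{M,p}(|\cC|=\infty)\le\phi^1_{\Delta,p}(o\leftrightarrow\partial\Delta)\le C\,\phi^1_{\Delta,\psd}(\rho\text{ open},\;o\leftrightarrow\partial\Delta).
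\]
Since $\PP(\rho\in\Omega\mid M)\ge1/3$, it follows that
\begin{align*}
\EE\big[\phi_{M,p}(|\cC|=\infty)\big]
&\le3\,\PP(\rho\in\Omega,\;\cE^c)+3\,\EE\big[\phi_{M,p}(|\cC|=\infty)\one_\cE\big]\\
&\le3\,\PP(\rho\in\Omega,\;\cE^c)+C\,\PP(\rho\in\Omega,\;\cE,\;\Delta=\overline{D_1}).
\end{align*}
Both events on the last line imply $A_3>N$. By Lemma~\ref{lem:three}, the right-hand side is at most $C\varepsilon^{c}$. This concludes the proof.
\end{proof}

\end{document}
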